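\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}_N}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle_N}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
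\numberwithin{equation}{section}

\title{$N$-uniform Wasserstein contraction for Kac's conservative particle system with Landau collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies Kac's conservative $N$-particle system with Landau (diffusive) collisions. Its semigroup is shown to contract the quadratic Wasserstein distance between any two initial laws, exponentially fast and uniformly in $N$. The estimate has no remainder term and needs no assumption on moments, regularity or chaos. For Maxwell molecules in dimension $d\ge3$, the contraction is strict and its best rate is $d-2+O(1/N)$. For all hard potentials $\gamma\in(0,1]$ in dimension $3$, it holds for large $N$ up to a multiplicative constant. The first result comes from an explicit curvature inequality. The second uses a coupling which rotates the driving noise, so that each particle feels the displacement of its collision partners essentially through averages only. An example shows that no such estimate holds for Maxwell molecules with jump collisions.
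\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{Kac's particle system with Landau collisions}~

In Kac's model \cite{Kac}, $N$ velocities in $\R^d$ undergo random binary collisions which conserve momentum and energy. When collisions become grazing, the relative velocity of each pair performs a Brownian motion on a sphere, at a speed proportional to $|v_i-v_j|^\gamma/N$. The large $N$ limit is then the space homogeneous Landau equation. One speaks of Maxwell molecules if $\gamma=0$, and of hard potentials if $\gamma\in(0,1]$. A central question in Kac's program is whether the system forgets its initial state at a rate independent of $N$.

\paragraph{Context}~

Let $P_t$ be the semigroup of the system. One of the strongest ways to express this loss of memory is the contraction
\begin{equation}\label{eq:goal}\tag{$*$}
\boxed{W_2(\pi P_t,\pi'P_t)\le C\,\e^{-\lambda t}\,W_2(\pi,\pi')\qquad\text{for all laws }\pi,\pi',}
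\end{equation}
with $C$ and $\lambda>0$ independent of $N$. It gives both the trend to equilibrium and the stability of the dynamics at every scale, down to the displacement of a few particles. It is equivalent \cite{Kuw} to the gradient bound $|\nabla P_t\Phi|^2\le C^2\e^{-2\lambda t}P_t|\nabla\Phi|^2$. For $C=1$ it is a positive curvature condition in the spirit of Bakry and \'Emery \cite{BGL}.

\paragraph{Literature}~

\emph{Kinetic equation.} Tanaka \cite{Tan} proved that $W_2$ does not increase between two solutions of the Boltzmann equation with Maxwell molecules. The same holds for the Landau equation \cite{Car16,FG}, and \cite{CDGT} gives a formula for the dissipation. For hard potentials, stability on bounded time intervals is proved in \cite{FG,FH}, and convergence to equilibrium in \cite{DV,Car15}.

\emph{Spectral gap and propagation of chaos.} Spectral gaps uniform in $N$ are classical \cite{CCL}, but they control a norm which is typically exponentially large in $N$. Mischler and Mouhot \cite{MM} deduced $N$-uniform relaxation from propagation of chaos. For Landau collisions, propagation of chaos is now well developed, including estimates uniform in time \cite{Car16,FG,FW,Tab,Guo,FLW}. These results compare the particle system with a solution of the limit equation, up to an error depending on $N$.

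\emph{Couplings of two particle systems.} Oliveira \cite{Oli} obtained a contraction for Kac's walk, at a rate which degenerates with $N$. Hauray \cite{Hau} obtained an $N$-uniform contraction for Kac's one-dimensional caricature, in a distance which compares energies. For the model with both conservation laws, the closest work is that of Rousset \cite{Rou}. With a parallel coupling of the collisions, he proved an $N$-uniform power law trend to equilibrium for Maxwell molecules, under moment bounds. Fournier and Guillin \cite{FG} adapted his argument to Landau collisions. For mean-field diffusions with additive noise, $N$-uniform contraction is known under convexity or weak interaction assumptions \cite{Mal,Ebe}.

\paragraph{Motivation}~

The result of \cite{Rou} has three limitations: the rate is algebraic, the constants depend on moments, and only Maxwell molecules are covered. Rousset showed that the first two cannot be removed with his coupling, whose contraction constant tends to $0$ as $N\to\infty$. He conjectured that this coupling is not optimal for Landau collisions. We confirm the conjecture, and remove all three limitations for these collisions.

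\paragraph{Summary of results}~

For Maxwell molecules, \eqref{eq:goal} holds with
\[
\boxed{C=1,\qquad \lambda=d-2-d/N,}
\]
and the limit value $d-2$ is optimal. The proof splits the generator into three sums of squares of Killing fields. One of them is invariant under all orthogonal mixings of the particles, so that its curvature can be estimated by a singular value decomposition.

For hard potentials in dimension $3$, \eqref{eq:goal} holds for all large $N$, with constants depending only on $\gamma$. Here the synchronous coupling expands distances. The proof rests on three facts.
\begin{enumerate}[(i)]
\item The displacement of a particle is damped by its own collisions, but it is passed on to the collision partners.
\item Near equilibrium, a rotation of the noise cancels this transfer, up to averages of the displacements. These averages are damped by the linearized Landau operator.
\item Far from equilibrium, a bounded weight limits the growth rate to a moment of order $2+\gamma$. The time integral of this moment is controlled by the energy alone.
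\end{enumerate}

Several tools are borrowed. Rotating the Brownian motions to improve a coupling is the idea used for the Landau equation in \cite{FG}, and infinitesimal rotations are the tangent processes of \cite{CM}. Linearized stability is used to obtain estimates uniform in time in \cite{DT}.

The constants for hard potentials are not explicit. Soft potentials, and jump collisions with hard potentials, are not treated.

\paragraph{Contents}~

Section~\ref{sec:not} gives the notation and the results. Section~\ref{sec:coupl} constructs the coupling. Section~\ref{sec:curv} proves the curvature inequality and gives two extremal examples. Section~\ref{sec:proofs} completes the proofs.

\section{Notation and precise results}\label{sec:not}

\subsection{Kinetic theory}

For $v,q\in(\R^d)^N$, we write $\av{g(v,q)}=\frac1N\sum_ig(v_i,q_i)$, $z_{ij}=v_i-v_j$ and $\mu_v=\frac1N\sum_i\delta_{v_i}$. The state space is
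\[
\Sp=\{v\in(\R^d)^N:\ \av{v}=0,\ \av{|v|^2}=1\},
\]
and $\pi_\infty$ is its uniform probability. A vector $q$ is tangent at $v$ if $\av{q}=0$ and $\av{v\cdot q}=0$. Set
\[
a(z)=|z|^\gamma(|z|^2\Id-z\otimes z),\qquad b(z)=\mathrm{div}\,a(z)=-(d-1)|z|^\gamma z .
\]
Kac's system with Landau collisions is the diffusion $(V_t)$ on $\Sp$ with generator
\[
\calL_N=\frac1N\sum_{i<j}(\nabla_i-\nabla_j)\cdot a(z_{ij})(\nabla_i-\nabla_j).
\]
It is well defined for $\gamma\in[0,1]$ and leaves $\pi_\infty$ invariant (see \cite{FG}). For a function $\ph$ on $\R^d$, define the symmetric function
\[
\ell\ph(v,v_*)=a(v-v_*):\big(\nabla^2\ph(v)+\nabla^2\ph(v_*)\big)+2b(v-v_*)\cdot\big(\nabla\ph(v)-\nabla\ph(v_*)\big).
\]
Then $\calL_N\av{\ph}=\frac12\iint\ell\ph\,\dd\mu_v\dd\mu_v$.

Let $\calP$ be the set of probabilities on $\R^3$ with mean $0$, with all moments $M_k(\mu)=\int|v|^k\dd\mu$ finite, and with $M_2=1$. Convergence in $\calP$ means convergence of the integrals of all continuous functions of polynomial growth. This is a Polish topology, and the sets $\{M_k\le R_k\text{ for all even }k\}$ are compact. The Gaussian element of $\calP$ with covariance $\Id/3$ is denoted by $\calM$.

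A path $f\in C([0,\infty),\calP)$ is a weak solution of the Landau equation if $\frac{\dd}{\dd t}\int\ph\,\dd f_t=\frac12\iint\ell\ph\,\dd f_t\dd f_t$ for all $\ph\in C_c^\infty$. The identity then extends to polynomials. We use the following known fact.

\begin{The}[\cite{FH,DV,Car15}]\label{th:known}
Let $d=3$ and $\gamma\in(0,1]$. Every weak solution $f\in C([0,\infty),\calP)$ converges to $\calM$ in total variation as $t\to\infty$.
\end{The}

Indeed, by \cite{FH}, weak solutions with a moment of order $>2$ are unique, and have finite entropy at positive times unless they are Dirac masses. By \cite{DV,Car15}, solutions with finite entropy and such a moment converge to the Maxwellian in $L^1$.

\subsection{Distances}

We equip $\Sp$ with the normalized geodesic distance $d_N(u,v)=\arccos\av{u\cdot v}$, and $W_2$ is the associated quadratic Wasserstein distance. Note that
\begin{equation}\label{eq:chord}
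\av{|u-v|^2}^{1/2}\le d_N(u,v)\le2\av{|u-v|^2}^{1/2}.
\end{equation}
For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm. The derivative of a map $g$ at $z$ in the direction $y$ is $g'(z;y)$. We write $[v]=(1+|v|^2)^{1/2}$. The constants $c,C>0$ never depend on $N$ or on the configuration.

\subsection{Results}

\begin{The}[Maxwell molecules]\label{th:max}
Let $\gamma=0$, $d\ge3$ and $N>d$. Let $c_N$ be the largest constant such that
\[
W_2(\pi P_t,\pi'P_t)\le\e^{-c_Nt}\,W_2(\pi,\pi')
\]
for all $t\ge0$ and all probabilities $\pi,\pi'$ on $\Sp$. Then, for a constant $C_d$ depending only on $d$,
\[
d-2-\frac dN\le c_N\le d-2+\frac{C_d}N .
\]
\end{The}

\begin{The}[Hard potentials]\label{th:hard}
Let $d=3$ and $\gamma\in(0,1]$. There exist $C,\lambda>0$ and $N_0$, depending only on $\gamma$, such that
\[
W_2(\pi P_t,\pi'P_t)\le C\e^{-\lambda t}\,W_2(\pi,\pi')
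\]
for all $N\ge N_0$, all $t\ge0$ and all probabilities $\pi,\pi'$ on $\Sp$.
\end{The}

\begin{Rem}~
\begin{enumerate}[(i)]
\item The diameter of $\Sp$ is bounded. Taking $\pi'=\pi_\infty$ therefore gives an exponential trend to equilibrium which is uniform in $N$ and in the initial law. This includes states in which a few particles carry all the energy.
\item The semigroup commutes with permutations. By \eqref{eq:chord}, both contraction estimates therefore hold, with an extra factor $2$, for the permutation symmetrized Euclidean distance of \cite{Rou}.
\end{enumerate}
\end{Rem}

The diffusive nature of the collisions is essential in Theorem~\ref{th:max}. The next statement uses the heavy tail mechanism of the first counterexample in \cite{Rou}.

\begin{Pro}\label{pro:jump}
Let $P_t^\beta$ be the semigroup of Kac's jump process with Maxwell molecules, in which each pair collides with scattering angle $\theta$ at rate $\beta(\dd\theta)/N$. Assume that $\int\theta^p\beta(\dd\theta)<\infty$ for some $p\in(1,2)$. There are points $x^N\in\Sp$ such that, for every $t\ge0$,
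\[
W_2(\delta_{x^N}P^\beta_t,\pi_\infty)\big/W_2(\delta_{x^N},\pi_\infty)\longrightarrow1\qquad(N\to\infty).
\]
\end{Pro}

\section{Coupling by rotation of the noise}\label{sec:coupl}

In this section $d=3$ and $\gamma\in(0,1]$.

\subsection{Infinitesimal couplings}

Let $\sigma(z)$ be the matrix of $y\mapsto|z|^{\gamma/2}z\times y$. It is odd and of class $C^1$, and $\sigma\sigma^T=a$. Attach an independent Brownian motion $B_{ij}=B_{ji}$ in $\R^3$ to each edge $\{i,j\}$. The particle system solves
\[
\dd V_i=\frac2N\sum_jb(V_i-V_j)\,\dd t+\sqrt{\frac2N}\sum_{j\ne i}\sigma(V_i-V_j)\,\dd B_{ij},
\]
which we abbreviate as $\dd V=\bb(V)\dd t+\bs(V)\dd B$.

Let $\Omega(v,q)$ be a skew-symmetric matrix acting on the coordinates of $B$. We assume that it is linear in $q$, with coefficients which are bounded measurable functions of $v$. Define $q_t$ by the linear equation
\begin{equation}\label{eq:q}
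\dd q=\bb'(V;q)\,\dd t+\big(\bs'(V;q)+\bs(V)\Omega(V,q)\big)\dd B,
\end{equation}
where $V_0=x\in\Sp$ and $q_0$ is tangent at $x$.

\begin{Lem}\label{lem:inf}
The vector $q_t$ is tangent at $V_t$. If, for a given $t$, one has $\E\av{|q_t|^2}\le r^2\av{|q_0|^2}$ for all $(x,q_0)$, then $W_2(\pi P_t,\pi'P_t)\le rW_2(\pi,\pi')$ for all $\pi,\pi'$.
\end{Lem}

\begin{proof}
Here $N$ is fixed. We truncate $\bb$ and $\bs$ away from $\Sp$, so that they are $C^1$ and Lipschitz. Let $x^\eps$ be the geodesic issued from $x$ with velocity $q_0$, and let $\Omega_s=\Omega(V_s,q_s)$. By L\'evy's theorem, $B^\eps=\int_0^\cdot\e^{\eps\Omega_s}\dd B_s$ is a Brownian motion. Let $V^\eps$ be the particle system started at $x^\eps$ and driven by $B^\eps$.

Put $\Delta^\eps=(V^\eps-V)/\eps-q$, and compare the coefficients at $V^\eps$ with those at $V+\eps q$. The drift and diffusion coefficients of $\Delta^\eps$ are then bounded by a constant times $|\Delta^\eps_s|+o^\eps_s$, where $o^\eps_s\to0$ pointwise and $o^\eps_s\le|q_s|$. Here we used $\|\e^{\eps\Omega}-\Id\|\le\eps\|\Omega\|$. Dominated convergence and Gronwall's lemma give $\E|\Delta_t^\eps|^2\to0$.

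Hence $q_t$ is tangent. Since geodesic and chordal distances agree to first order, we also get
\[
\limsup_{\eps\downarrow0}\eps^{-1}W_2(\delta_{x^\eps}P_t,\delta_xP_t)\le r\av{|q_0|^2}^{1/2}.
\]
The map $x\mapsto\delta_xP_t$ is continuous. Integrating along a minimizing geodesic gives $W_2(\delta_xP_t,\delta_yP_t)\le r\,d_N(x,y)$. It remains to integrate the square of this bound against an optimal coupling of $\pi$ and $\pi'$.
\end{proof}

For a function $F(v,q)$, let $\calG F$ be the drift of $F(V_t,q_t)$, and let $\calQ(F)$ be the time derivative of its quadratic variation. We use throughout the notation
\[
I=\av{|q|^2},\qquad D=\av{[v]^\gamma|q|^2},\qquad m=\av{[v]^{2+\gamma}},\qquad h(\ph)=\av{\nabla\ph(v)\cdot q}.
\]
Thus $I\le D$ and $m\ge1$. Tangency means that $h$ vanishes on the collision invariants $1,v,|v|^2$.

If $\Phi$ is smooth, It\^o's formula gives $\calG(\nabla\Phi\cdot q)=\nabla\calL_N\Phi\cdot q$. Indeed, the only term containing $\Omega$ pairs the symmetric matrix $\nabla^2\Phi$ with the skew matrix $\bs\Omega\bs^T$. Taking $\Phi=\av{\psi}$, we obtain for every choice of $\Omega$
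\begin{equation}\label{eq:h}
\calG h(\psi)=h(L_{\mu_v}\psi),\qquad L_\mu\psi:=\int\ell\psi(\cdot,v_*)\,\mu(\dd v_*).
\end{equation}

\subsection{Screening the collision partners}

Consider the open neighbourhood of $\calM$
\[
U_0=\Big\{\mu\in\calP:\ M_{16}(\mu)<M_{16}(\calM)+1,\ \int v\otimes v\,\dd\mu<\tfrac12\Id\Big\}.
\]
There is $c_0>0$ such that, for $\mu\in U_0$ and $u\in\R^3$,
\begin{equation}\label{eq:ell}
a*\mu(u)\ge\tfrac13\Id,\qquad\int|u-v|^\gamma\mu(\dd v)\ge c_0[u]^\gamma .
\end{equation}
To see this, write $z=u-v$ and let $\xi$ be a unit vector. Then $\xi\cdot a(z)\xi\ge|z\times\xi|^{2+\gamma}$ and $\int|z\times\xi|^2\dd\mu\ge1/2$, so the first bound follows from Jensen's inequality. The second follows from H\"older's inequality, since $\int|z|^2\dd\mu=[u]^2$ and $\int|z|^4\dd\mu\le C[u]^4$.

For each $i$, define three matrices with three rows, whose $3\times3$ blocks are indexed by the edges. The blocks vanish on edges not containing $i$, and on the edge $\{i,j\}$ they are
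\[
\Sigma_i:\ N^{-1/2}\sigma(z_{ij}),\qquad \Theta_i^0:\ N^{-1/2}\sigma'(z_{ij};q_i),\qquad Y_i:\ N^{-1/2}\sigma'(z_{ij};q_j).
\]
The noise acting on $V_i$ is $\sqrt2\,\Sigma_i\dd B$. We write the noise acting on $q_i$ as $\sqrt2\,\Theta_i\dd B$. If $\Omega=0$, then $\Theta_i=\Theta_i^0-Y_i$, and $Y_i$ is the transfer from the partners. Set
\[
A_i=\Sigma_i\Sigma_i^T=a*\mu_v(v_i),\qquad S_i=\tfrac12(Y_i\Sigma_i^T+\Sigma_iY_i^T)=-\tfrac12h\big(a(v_i-\cdot)\big).
\]
The next lemma replaces $Y_i$ by a term involving only the average $S_i$.

\begin{Lem}\label{lem:screen}
For $\mu_v\in U_0$, there is a skew matrix $\Omega_*(v,q)$, linear in $q$ with bounded continuous coefficients, for which
\[
\Theta_i=\Theta_i^0-S_iA_i^{-1}\Sigma_i+R_i,\qquad\frac1N\sum_i\|R_i\|^2\le CN^{-1/2}I,\qquad\|\bs\Omega_*\|_{\rm op}^2\le CN^{1/2}I .
\]
\end{Lem}

\begin{proof}
Let $G_i=Y_i-S_iA_i^{-1}\Sigma_i$ and $\Sigma_i^+=\Sigma_i^TA_i^{-1}$. The matrix $G_i\Sigma_i^T=Y_i\Sigma_i^T-S_i$ is skew. Hence
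\[
\Omega_i=\Sigma_i^+G_i-(\Sigma_i^+G_i)^T-\Sigma_i^+G_i\Sigma_i^T(\Sigma_i^+)^T
\]
is skew, involves only the edges containing $i$, and satisfies $\Sigma_i\Omega_i=G_i$. With $\Omega_*=\sum_i\Omega_i$, the formula for $\Theta_i$ holds with $R_i=\sum_{j\ne i}\Sigma_i\Omega_j$.

Let $\rho=\max_i[v_i]\le CN^{1/16}$. We have $\|Y_i\|^2\le C\rho I$, and each of $\|\sigma(z_{ij})\|^2$, $\|\Sigma_i\|^2$ and $\|\bs\|^2_{\rm op}$ is at most $C\rho^3$. By \eqref{eq:ell}, $\|\Sigma_i^+\|_{\rm op}^2\le3$. Moreover, $\Sigma_i^T(\Sigma_i^+)^T$ is an orthogonal projection. Therefore
\[
\|\Omega_i\|^2\le C\|G_i\|^2\le C\rho^4I .
\]
Each edge has two endpoints, so $\|\Omega_*\|_{\rm op}\le2\max_i\|\Omega_i\|$ and $\|R_i\|^2\le2\sum_{j\ne i}\|\Sigma_i\Omega_j\|^2$. The product $\Sigma_i\Omega_j$ uses only the block row $\{i,j\}$ of $\Omega_j$. Thus $\sum_{i\ne j}\|\Sigma_i\Omega_j\|^2\le C\rho^3\|\Omega_j\|^2/N$ for each fixed $j$.

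We obtain $\frac1N\sum_i\|R_i\|^2\le C\rho^7I/N$ and $\|\bs\Omega_*\|^2_{\rm op}\le C\rho^7I$. Since $\rho^7\le CN^{1/2}$, the lemma follows.
\end{proof}

\section{The curvature inequality and its sharpness}\label{sec:curv}

In this section $\gamma=0$, $d\ge3$ and $N>d$. Unless stated otherwise, gradients are taken on $\Sp$ with the metric induced by $(\R^d)^N$. Define
\[
\Gamma_2(\Phi)=\tfrac12\calL_N|\nabla\Phi|^2-\nabla\Phi\cdot\nabla\calL_N\Phi .
\]

\subsection{The curvature inequality}

A Killing field $X$ satisfies $X(\nabla\Phi\cdot\nabla\Psi)=\nabla X\Phi\cdot\nabla\Psi+\nabla\Phi\cdot\nabla X\Psi$. Applying this twice, we see that any representation $\calL_N=\sum_\alpha X_\alpha^2$ by Killing fields gives
\begin{equation}\label{eq:killing}
\Gamma_2(\Phi)=\sum_\alpha|\nabla X_\alpha\Phi|^2 .
\end{equation}
For two particles, this expression appears in \cite{CDGT}. One such representation is given by the components of the fields $N^{-1/2}z_{ij}\wedge(\nabla_i-\nabla_j)$, $i<j$. The lower bound uses another one.

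\begin{Pro}\label{pro:curv}
For every smooth $\Phi$, one has $\Gamma_2(\Phi)\ge(d-2-d/N)|\nabla\Phi|^2$.
\end{Pro}

\begin{proof}
{\bf Step 1: Splitting the generator.} Let $E=\{v:\sum_iv_i=0\}$. For $v,p\in E$, expanding the square gives
\begin{equation}\label{eq:split}
\frac1N\sum_{i<j}|z_{ij}\wedge(p_i-p_j)|^2=\sum_i|v_i\wedge p_i|^2+\frac1N\Big|\sum_iv_i\wedge p_i\Big|^2+\frac1{2N}\sum_{i,j}|v_i\wedge p_j+v_j\wedge p_i|^2 .
\end{equation}
The cross terms vanish because $\sum_j(v_i\wedge p_j+v_j\wedge p_i)=0$. Up to normalization, the left side is the alignment functional expanded in \cite{Rou}.

Each component of each bivector in \eqref{eq:split} is a skew bilinear form $p\cdot Jv$ on $E$, and so defines a Killing field $Jv\cdot\nabla$. A sum of squares of Killing fields is symmetric in $L^2(\pi_\infty)$, hence determined by its carr\'e du champ. The right side of \eqref{eq:split} therefore gives a representation of $\calL_N$. In \eqref{eq:killing} we keep only the fields $X_\alpha=J_\alpha v\cdot\nabla$ coming from the last sum.

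These fields are linear, so we may rescale the sphere to $|v|=1$. Choose an orthonormal basis of $(1,\dots,1)^\perp\subset\R^N$. It identifies $E$ with the $d\times n$ matrices, where $n=N-1\ge d$. Let $T=vv^T$ and $R=v^Tv$. The last sum in \eqref{eq:split} equals
\[
\tfrac1N\big(|v|^2|p|^2-p\cdot Tp+p\cdot pR-(v\cdot p)^2\big).
\]
In other words, for every $v\in E$,
\begin{equation}\label{eq:cov}
\sum_\alpha J_\alpha v\otimes J_\alpha v=\frac1N(\mathbb B-v\otimes v),\qquad\mathbb Bp:=|v|^2p-Tp+pR .
\end{equation}
The trace of this identity gives $\sum_\alpha|J_\alpha v|^2=(d-1)|v|^2$ on $E$.

{\bf Step 2: Eliminating the Hessian.} Let $q=\nabla\Phi(v)$. Let $H$ be the Hessian of $\Phi$ on the sphere at $v$, extended by $Hv=0$. Then
\[
\nabla X_\alpha\Phi=HJ_\alpha v-J_\alpha q+(v\cdot J_\alpha q)v .
\]
Square this, sum over $\alpha$, and use \eqref{eq:cov} together with its derivative in the direction $q$. This gives
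\begin{equation}\label{eq:defect}
\sum_\alpha|\nabla X_\alpha\Phi|^2=(d-1)|q|^2-\frac1N\Big(q\cdot\mathbb Bq+\Tr(H\mathbb B')-\Tr(H\mathbb BH)\Big),
\end{equation}
where $\mathbb B'p=-T'p+pR'$, $T'=qv^T+vq^T$ and $R'=q^Tv+v^Tq$. We must bound the bracket by $(N+d)|q|^2$.

By continuity we may assume that $v$ has rank $d$. In singular value coordinates, $v_{aj}=\sqrt{t_a}\,\one_{a=j}$ with $t_a>0$ and $\sum_{a\le d}t_a=1$. Put $t_j=0$ and $q_{jk}=0$ for $j>d$. In these coordinates $\mathbb B$ is diagonal, with eigenvalue $\lambda_x=1-t_a+t_j>0$ at the index $x=(a,j)$. Maximizing over each entry of the symmetric matrix $H$ gives
\begin{equation}\label{eq:bures}
\Tr(H\mathbb B')-\Tr(H\mathbb BH)\le\sum_{\{x,y\},\,x\ne y}\frac{(\mathbb B'_{xy})^2}{\lambda_x+\lambda_y}+\sum_x\frac{(\mathbb B'_{xx})^2}{4\lambda_x}.
\end{equation}

{\bf Step 3: Estimating the sums.} Let $\xi_a=q_{aa}$ and $s=|q|^2-|\xi|^2$. Clearly $q\cdot\mathbb Bq\le|\xi|^2+2s$.

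The off-diagonal entries of $\mathbb B'$ are of two kinds. The entry between $(a,j)$ and $(b,j)$ is $-T'_{ab}$, and $(T'_{ab})^2\le(t_a+t_b)(q_{ab}^2+q_{ba}^2)$. Its denominator is at least $1\ge t_a+t_b$. These entries contribute at most $ns$.

The entry between $(a,j)$ and $(a,k)$ is $R'_{jk}$, and $(R'_{jk})^2\le(t_j+t_k)(q_{jk}^2+q_{kj}^2)$. The ratio $(t_j+t_k)/(2-2t_a+t_j+t_k)$ is at most $1$. It is at most $1/2$ when $t_a\le1/2$, which holds for all but at most one $a$. These entries contribute at most $\frac{d+1}2s$.

Set $y_a=\sqrt{t_a}\,\xi_a$, and $y_j=0$ for $j>d$. The diagonal sum in \eqref{eq:bures} is
\[
\sum_{a\le d}\sum_{j\le n}\frac{(y_a-y_j)^2}{1-t_a+t_j}.
\]
Tangency means that $\xi$ is orthogonal to the unit vector $(\sqrt{t_a})_{a\le d}$. The Cauchy--Schwarz inequality in the orthogonal complement of that vector gives
\[
(y_a-y_j)^2\le\big(t_a+t_j-(t_a-t_j)^2\big)|\xi|^2 .
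\]
Each $j>d$ thus contributes at most $\sum_at_a|\xi|^2=|\xi|^2$. For $a<j\le d$, put $u=t_a-t_j$. The indices $(a,j)$ and $(j,a)$ together contribute at most
\[
\frac{2(t_a+t_j-u^2)}{1-u^2}|\xi|^2\le2(t_a+t_j)|\xi|^2 ,
\]
and these terms add up to $2(d-1)|\xi|^2$.

The bracket in \eqref{eq:defect} is therefore at most
\[
\big(N+\tfrac{d+3}2\big)s+(N+d-2)|\xi|^2\le(N+d)|q|^2 .\qedhere
\]
\end{proof}

\subsection{Two extremal examples}

\begin{Lem}[Sharpness]\label{lem:sharp}
For $N\ge4$, there are a polynomial $\Phi$ and a point of $\Sp$ at which $\nabla\Phi\ne0$ and $\Gamma_2(\Phi)\le(d-2+C_d/N)|\nabla\Phi|^2$.
\end{Lem}

\begin{proof}
Let $r=\sqrt N/2$, and let $(e_a)$ be the canonical basis of $\R^d$. Take
\[
v=(re_1,-re_1,re_2,-re_2,0,\dots,0),\qquad q=(e_1,-e_1,-e_2,e_2,0,\dots,0).
\]
The vector $q$ is tangent at $v$. Choose $\Phi$ with ambient gradient $q$ at $v$, and with a block diagonal ambient Hessian $H$ given by
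\[
rH_1=rH_2=\Id,\qquad rH_3=rH_4=-\Id,\qquad rH_j=e_2\otimes e_2-e_1\otimes e_1\quad(j>4).
\]
Use \eqref{eq:killing} with the fields $N^{-1/2}Jv\cdot\nabla$ attached to pairs. Here $(Jv)_i=-(Jv)_j=\omega z_{ij}$, and $\omega$ runs over the matrices $e_a\otimes e_b-e_b\otimes e_a$ with $a<b$. Bounding tangential gradients by ambient ones gives $\Gamma_2(\Phi)\le\frac1N\sum|HJv-Jq|^2$.

Pairs with $i,j>4$ contribute nothing to this sum, and pairs with $i,j\le4$ contribute $O(1)$. Let $i\le4<j$. The $i$-th component of $HJv-Jq$ vanishes. The $j$-th component is $\pm(rH_j-\Id)\omega e_1$ if $i\le2$, and $\pm(rH_j+\Id)\omega e_2$ otherwise. In both cases the sum of its squared norms over $\omega$ is $d-2$. Since $|q|^2=4$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:jump}]
A collision sends $(v,v_*)$ to $(v+\zeta,v_*-\zeta)$, where $|\zeta|\le\theta|v-v_*|/2$. Given $\theta$, the mean of $\zeta$ is $-\sin^2(\theta/2)(v-v_*)$. The inequality $|v+\zeta|^p\le|v|^p+p|v|^{p-2}v\cdot\zeta+C|\zeta|^p$ thus yields $\E\av{|V_t|^p}\le\e^{Ct}\av{|V_0|^p}$.

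For $V_0=x^N=\sqrt{N/2}\,(e_1,-e_1,0,\dots,0)$, this bound tends to $0$. If $V'$ has law $\pi_\infty$, then $\E\av{|V'|^k}$ is bounded in $N$ for every $k$. By H\"older's inequality, $\E|\av{V_t\cdot V'}|\to0$, uniformly over all couplings. Hence $W_2(\delta_{x^N}P_t^\beta,\pi_\infty)\to\arccos0$ for every $t\ge0$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{th:max}}

Let $\kappa=d-2-d/N$. The generator preserves the polynomials of degree at most $k$, for every $k$. Differentiating $s\mapsto P_s|\nabla P_{t-s}\Phi|^2$ and using Proposition~\ref{pro:curv}, we get
\begin{equation}\label{eq:grad}
|\nabla P_t\Phi|^2\le\e^{-2\kappa t}P_t|\nabla\Phi|^2
\end{equation}
for polynomials, and then for all $\Phi\in C^1(\Sp)$ by density.

We now apply Kuwada's duality \cite{Kuw}. We recall an argument which needs only smooth test functions. Let $(\rho_s)_{s\in[0,1]}$ be a $W_2$-geodesic from $\pi$ to $\pi'$, with velocity field $u_s$. Let $\Phi_s$ be smooth and compactly supported in $s\in(0,1)$. With gradients taken for the metric $d_N$, \eqref{eq:grad} gives
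\[
\Big|\iint\partial_s\Phi_s\,\dd(\rho_sP_t)\dd s\Big|=\Big|\iint\nabla P_t\Phi_s\cdot u_s\,\dd\rho_s\dd s\Big|\le\e^{-\kappa t}W_2(\pi,\pi')\,\|\nabla\Phi\|_{L^2(\rho_sP_t\,\dd s)} .
\]
So $(\rho_sP_t)_s$ solves a continuity equation with a velocity field of $L^2$ norm at most $\e^{-\kappa t}W_2(\pi,\pi')$. This norm bounds the distance between the endpoints \cite{AGS,Erb}. Hence $c_N\ge\kappa$.

Conversely, expand $\Phi$ to first order along an optimal coupling of $\delta_xP_t$ and $\delta_yP_t$, and let $y\to x$. This gives \eqref{eq:grad} with $c_N$ in place of $\kappa$. Differentiating at $t=0$ yields $\Gamma_2(\Phi)\ge c_N|\nabla\Phi|^2$, and Lemma~\ref{lem:sharp} gives the upper bound. \qed

\subsection{Weighted coupling creation}

From now on $d=3$ and $\gamma\in(0,1]$. For a small $\eps>0$, set
\[
w(v)=4-3[v]^{-\eps}\in[1,4],\qquad F_1=\av{w(v)|q|^2}.
\]
For $u\in\R^3$, let $\ph_u=(a(u-\cdot),b(u-\cdot))$, seen as a vector valued function. Put
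\[
Z=\int|h(\ph_u)|^2\,\mu_v(\dd u).
\]

\begin{Lem}\label{lem:creation}
One can fix $\eps>0$ so that the following estimates hold.
\begin{enumerate}[(i)]
\item If $\Omega=0$, then $\calG F_1\le-D+CmI$ at every $v\in\Sp$.
\item If $\mu_v\in U_0$ and $\Omega=\Omega_*$, then $\calG F_1\le-c_0D+C_1Z+CN^{-1/2}I$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $y\in\R^3$ and $y_r=y\cdot z/|z|$. Direct differentiation gives
\[
y\cdot b'(z;y)=-2|z|^\gamma(|y|^2+\gamma y_r^2),\qquad\|\sigma'(z;y)\|^2=2|z|^\gamma\big(|y|^2+(\gamma+\tfrac{\gamma^2}4)y_r^2\big).
\]
Consequently,
\begin{equation}\label{eq:self}
4y\cdot b'(z;y)+2\|\sigma'(z;y)\|^2\le-4|z|^\gamma|y|^2,\qquad\|\sigma'(z;y)\|^2\le\tfrac92|z|^\gamma|y|^2 .
\end{equation}
Write $w_i=w(v_i)$ and $\nu_i=\frac1N\sum_j|z_{ij}|^\gamma$, so that $\big|\nu_i-|v_i|^\gamma\big|\le1$. The drift of $q_i$ is $\frac2N\sum_jb'(z_{ij};q_i)+2\beta_i$, where $\beta_i=h(b(v_i-\cdot))$.

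In It\^o's formula for $w_i|q_i|^2$, the terms containing derivatives of $w$ are
\[
|q_i|^2\big(A_i:\nabla^2w_i+2\,b*\mu_v(v_i)\cdot\nabla w_i\big)+4\nabla w_i\cdot\Sigma_i\Theta_i^Tq_i .
\]
To bound them we use
\[
[v]|\nabla w|+[v]^2\|\nabla^2w\|\le C\eps,\qquad\|\Sigma_i\|^2=\Tr A_i\le C([v_i]^{2+\gamma}+m),\qquad|b*\mu_v(v_i)|\le C[v_i]^{1+\gamma}.
\]
Together with \eqref{eq:self}, this gives, with $C$ independent of $\eps$,
\begin{equation}\label{eq:ito}
\begin{split}
\calG(w_i|q_i|^2)\le{}&w_i\Big(-4\nu_i|q_i|^2+4q_i\cdot\beta_i+2\|\Theta_i\|^2-2\|\Theta_i^0\|^2\Big)\\
&+C\eps\Big(([v_i]^\gamma+m)|q_i|^2+\|\Theta_i\|^2\Big).
\end{split}
\end{equation}

(i) Here $\Theta_i=\Theta_i^0-Y_i$, and the average over $i$ of $\|\Theta_i\|^2$ is at most $CD$. The terms $q_i\cdot\beta_i$ and $\Theta_i^0:Y_i$ are bounded by $\frac CN\sum_j|z_{ij}|^\gamma|q_i||q_j|$. Since $2\gamma\le2$, the average of this bound is at most $C\av{[v]^\gamma|q|}\av{|q|}\le CI$. The transfer term satisfies
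\[
\frac2N\sum_iw_i\|Y_i\|^2\le\frac9{N^2}\sum_{i,j}w_i(|v_i|^\gamma+|v_j|^\gamma)|q_j|^2\le9\av{w}D+CI .
\]
Moreover, $\av{w}\le1+3\eps\av{\log[v]}\le1+3\eps$. Hence
\[
\calG F_1\le\av{(9+C\eps-4w(v))[v]^\gamma|q|^2}+CmI .
\]
Take $\eps$ with $C\eps\le1$. As $w\to4$ at infinity, the coefficient $9+C\eps-4w$ is at most $-1$ outside a fixed ball. This proves (i).

(ii) By Lemma~\ref{lem:screen}, \eqref{eq:ell} and Young's inequality,
\[
2\|\Theta_i\|^2-2\|\Theta_i^0\|^2\le\tfrac29\|\Theta_i^0\|^2+C(\|S_i\|^2+\|R_i\|^2)\le\nu_i|q_i|^2+C(\|S_i\|^2+\|R_i\|^2).
\]
Also $4q_i\cdot\beta_i\le\nu_i|q_i|^2+C|\beta_i|^2$, and $m\le C$ on $U_0$. So \eqref{eq:ito} is at most
\[
(-2c_0+C\eps)[v_i]^\gamma|q_i|^2+C\big(|h(\ph_{v_i})|^2+\|R_i\|^2\big).
\]
We require in addition that $C\eps\le c_0$, and average over $i$.
\end{proof}

\begin{Lem}\label{lem:qv}
Let $\psi\in C_c^\infty(\R^3)$. In both cases of Lemma~\ref{lem:creation},
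\[
\calQ(h(\psi))\le C_\psi N^{-1/2}(D+mI),\qquad\calQ(F_1)\le CI(D+mI).
\]
\end{Lem}

\begin{proof}
Let $g(v,q)$ be a function of one particle. Separate the two noise terms in \eqref{eq:q}, and use the bound on $\|\bs\Omega_*\|_{\rm op}$ for the second one. This gives
\[
\calQ(\av{g})\le\frac C{N^3}\sum_{i,j}\Big(|z_{ij}|^{2+\gamma}|\nabla_vg_i|^2+|z_{ij}|^\gamma(|q_i|^2+|q_j|^2)|\nabla_qg_i|^2\Big)+CN^{-1/2}I\av{|\nabla_qg|^2}.
\]
For $g=\nabla\psi(v)\cdot q$, we have $|\nabla_vg|\le C|q|/[v]$ and $|\nabla_qg|\le C$. The first term is then at most $C(D+mI)/N$. For $g=w(v)|q|^2$, the same derivative bounds hold with an extra factor $|q_i|\le(NI)^{1/2}$, and the last term is at most $CN^{-1/2}I^2$.
\end{proof}

\subsection{Damping of the averages}

The next lemma controls $Z$ by finitely many averages which are themselves damped.

\begin{Lem}\label{lem:modes}
There are constants $\lambda_*,C_2>0$ with the following property. For every $\eta>0$, there exist $\psi_1,\dots,\psi_n\in C_c^\infty(\R^3)$ and an open set $U$ with $\calM\in U\subset U_0$ such that
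\[
Z\le\eta I+C_2\sum_kh(\psi_k)^2,\qquad2\sum_kh(\psi_k)\,h(L_{\mu_v}\psi_k)\le\eta I-\lambda_*\sum_kh(\psi_k)^2,
\]
for every $N$, every $v\in\Sp$ with $\mu_v\in U$, and every $q$ tangent at $v$.
\end{Lem}

\begin{proof}
In this proof, $L^2$ and $H^1$ refer to the measure $\calM$, which we identify with its density.

{\bf Step 1: The linearized operator.} Let $A=a*\calM$. This matrix is smooth, its derivatives grow polynomially, and $\frac13\Id\le A\le C[v]^{2+\gamma}\Id$. Since $a(z)z=0$, integration by parts gives, for $\ph\in C_c^\infty$,
\[
-\int\ph\,L_\calM\ph\,\dd\calM=\frac12\iint\big|\sigma(v-v_*)^T(\nabla\ph(v)-\nabla\ph(v_*))\big|^2\calM(\dd v)\calM(\dd v_*).
\]
It also gives $L_\calM=L^0+K$, where $L^0\ph=\calM^{-1}\mathrm{div}(\calM A\nabla\ph)$, and where $K$ is the integral operator on $L^2$ with kernel
\[
\frac1{\calM(v)\calM(v_*)}\sum_{\alpha,\beta}\partial_{v_\alpha}\partial_{v_{*\beta}}\big(a_{\alpha\beta}(v-v_*)\calM(v)\calM(v_*)\big).
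\]
This kernel is symmetric and continuous, with polynomial growth. Its gradient is bounded by a polynomial times $1+|v-v_*|^{\gamma-1}$, which is locally square integrable. Hence
\begin{equation}\label{eq:K}
|K\ph(v)|+|\nabla K\ph(v)|\le C[v]^C\|\ph\|_{L^2}.
\end{equation}

Let $\mathcal D$ be the completion of $C_c^\infty$ for the squared norm $\calE(\ph)+\|\ph\|^2_{L^2}$, where $\calE(\ph)=\int A\nabla\ph\cdot\nabla\ph\,\dd\calM$. It contains the $C^1$ functions whose gradient grows polynomially. It embeds continuously in $H^1$, hence compactly in $L^2$. So $-L_\calM$ defines a nonnegative self-adjoint operator with form domain $\mathcal D$ and compact resolvent.

Its kernel consists of the $\ph$ for which $\nabla\ph(v)-\nabla\ph(v_*)$ is parallel to $v-v_*$ almost everywhere. As is classical \cite{DL}, these are the collision invariants. Let $\Pi$ be the orthogonal projection on this kernel. Let $(\chi_k)_{k\ge1}$ be an orthonormal basis of eigenfunctions of its orthogonal complement, with eigenvalues $\lambda_k\ge\lambda_*>0$.

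{\bf Step 2: Truncating the eigenfunctions.} Let $\chi=\chi_k$ and $\lambda=\lambda_k$. We claim that there are $\psi\in C_c^\infty$ for which $\psi-\chi$ and $L_\calM\psi+\lambda\psi$ are both arbitrarily small in $H^1$.

Let $\theta=\min([v],r)^l$, and test the equation $-L^0\chi=\lambda\chi+K\chi$ against $\theta^2\chi$. By \eqref{eq:K}, with constants independent of $r$,
\[
\calE(\theta\chi)=\int\big(\theta^2\chi(\lambda\chi+K\chi)+\chi^2A\nabla\theta\cdot\nabla\theta\big)\dd\calM\le C\int[v]^\gamma\theta^2\chi^2\dd\calM+C .
\]
Combine this with the Gaussian inequality $\int[v]^2\ph^2\dd\calM\le C\|\ph\|_{H^1}^2$, applied to $\theta\chi$. Since $\gamma<2$, the integral on the right can be absorbed. Letting $r\to\infty$, we find that $[v]^l\chi$ and $[v]^l\nabla\chi$ belong to $L^2$ for every $l$.

The same then holds for $[v]^l\nabla^2\chi$. This follows from the interior $H^2$ estimate on balls of radius $1/[v]$. On such a ball, $\calM$ varies by a bounded factor, and the constant of the estimate is polynomial in $[v]$. Also $L^0\chi=-\lambda\chi-K\chi\in H^1$, so $\chi\in H^3_{\rm loc}$.

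Let $\zeta_r=\zeta(\cdot/r)$ be a smooth cutoff. The weighted bounds show that $\zeta_r\chi\to\chi$ and
\[
L^0(\zeta_r\chi)=\zeta_rL^0\chi+2A\nabla\zeta_r\cdot\nabla\chi+\chi L^0\zeta_r\longrightarrow L^0\chi
\]
in $H^1$. By \eqref{eq:K}, $K(\zeta_r\chi)\to K\chi$ in $H^1$ as well. Mollifying $\zeta_r\chi$ proves the claim.

{\bf Step 3: Choosing the neighbourhood.} Let $\alpha_k(u)=\int\ph_u\chi_k\,\dd\calM$. For each $u$, the expansion $\ph_u=\Pi\ph_u+\sum_k\alpha_k(u)\chi_k$ converges in $\mathcal D$. Its partial sums are bounded in $\mathcal D$ by a polynomial in $u$. By dominated convergence, there is $n$ such that
\[
\int\Big\|\ph_u-\Pi\ph_u-\sum_{k\le n}\alpha_k(u)\chi_k\Big\|_{H^1}^2\calM(\dd u)<\frac\eta4 .
\]
Set $C_2=1+2\int\|\ph_u\|_{L^2}^2\calM(\dd u)$. By Step 2, we can choose $\psi_1,\dots,\psi_n\in C_c^\infty$ so that, with $r_u=\ph_u-\Pi\ph_u-\sum_{k\le n}\alpha_k(u)\psi_k$, the following inequalities hold at $\mu=\calM$:
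\begin{gather*}
\iint|\nabla r_u(v)|^2\mu(\dd v)\mu(\dd u)<\frac\eta2,\qquad\int\|\ph_u\|_{L^2}^2\,\mu(\dd u)<\frac{C_2}2,\\
\sum_k\int|\nabla(L_\mu\psi_k+\lambda_k\psi_k)|^2\dd\mu<\lambda_*\eta .
\end{gather*}
Since $a$ and $b$ are $C^1$, each left side is a multiple integral, with respect to $\mu$, of a continuous function of polynomial growth. The inequalities therefore define an open neighbourhood $U$ of $\calM$ in $U_0$.

Let $\mu_v\in U$. We have $h(\Pi\ph_u)=0$, and $|h(\ph)|^2\le I\int|\nabla\ph|^2\dd\mu_v$ for every $\ph$. By the Cauchy--Schwarz and Bessel inequalities,
\[
|h(\ph_u)|^2\le2I\int|\nabla r_u|^2\dd\mu_v+2\|\ph_u\|_{L^2}^2\sum_kh(\psi_k)^2 .
\]
Integrating in $u$ gives the first estimate. The second follows by summing
\[
2h(\psi_k)h(L_{\mu_v}\psi_k)\le-\lambda_*h(\psi_k)^2+\lambda_*^{-1}h(L_{\mu_v}\psi_k+\lambda_k\psi_k)^2 .\qedhere
\]
\end{proof}

\subsection{Moment control and time spent away from equilibrium}

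Write $\mu_t=\mu_{V_t}$ and $m_t=\av{[V_t]^{2+\gamma}}$. Although $m_0$ can be of order $N^{\gamma/2}$, its time integral is under control.

\begin{Lem}\label{lem:exp}
For all $\theta,\tau>0$, one has $\displaystyle\limsup_{N\to\infty}\sup_{x\in\Sp}\E_x\exp\Big(\theta\int_0^\tau m_t\,\dd t\Big)<\infty$.
\end{Lem}

\begin{proof}
The process $\av{[V_t]}$ takes values in $[1,\sqrt2]$. Since $\nabla^2[v]\ge[v]^{-3}\Id$ and $|\nabla[v]|\le1$, its drift is at least
\[
\iint\big(2[v]^{-3}|v-v_*|^{2+\gamma}-4|v-v_*|^{1+\gamma}\big)\mu_t(\dd v)\mu_t(\dd v_*)\ge c\,m_t-C .
\]
Here we used $\mu_t(|v|\le\sqrt2)\ge1/2$ and $1+\gamma\le2$. Its martingale part $X$ therefore satisfies $c\int_0^\tau m_t\dd t\le1+C\tau-X_\tau$. The quadratic variation of $X$ is at most $\frac CN\int_0^\tau m_t\dd t$. The exponential martingale of $-sX$ then gives
\[
\E_x\exp\Big(\big(cs-Cs^2/N\big)\int_0^\tau m_t\,\dd t\Big)\le\e^{s(1+C\tau)} .
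\]
Take $s=2\theta/c$.
\end{proof}

\begin{Lem}\label{lem:time}
There is a constant $\Lambda$ such that, for every neighbourhood $U$ of $\calM$, every $\epsilon>0$ and every sufficiently large $\tau$, the event
\[
\mathcal A=\Big\{\sup_{1\le t\le\tau}m_t<\Lambda,\quad\int_1^\tau\one_{\mu_t\notin U}\,\dd t<\epsilon\tau\Big\}
\]
satisfies $\inf_{x\in\Sp}\mathbb P_x(\mathcal A)\to1$ as $N\to\infty$.
\end{Lem}

\begin{proof}
We start with the usual moment inequality \cite{DV}. For $\mu\in\calP$, an even $k\ge4$ and $\ph=|v|^k$,
\begin{align}
\frac12\iint\ell\ph\,\dd\mu\dd\mu&\le k\iint|v-v_*|^\gamma|v|^{k-2}(k|v_*|^2-2|v|^2)\,\dd\mu\dd\mu\nonumber\\
&\le-2kM_{k+\gamma}+2kM_k+2k^2M_{k-2+\gamma}\le C_k-M_k^{1+\gamma/k}.\label{eq:povzner}
\end{align}
We used $M_{k-2}M_{2+\gamma}\le M_{k-2+\gamma}$, which is Chebyshev's association inequality for the probability $|v|^2\mu(\dd v)$.

Let $x^N\in\Sp$ be arbitrary initial points. By \eqref{eq:povzner} and Jensen's inequality, $\E M_k(\mu_t)$ is bounded uniformly in $N$ and $t\ge1/2$. The martingale part of $M_k(\mu_t)$ has quadratic variation rate at most $CM_{2k+\gamma}(\mu_t)/N$. By Doob's inequality, $\E\sup_{1/2\le t\le\tau}M_k(\mu_t)$ is bounded in $N$, for all $k$ and $\tau$.

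For $\ph\in C_c^\infty$, the process $\int\ph\,\dd\mu_t$ has drift bounded by $Cm_t$ and quadratic variation rate bounded by $Cm_t/N$. Hence the laws of $(\mu_t)_{t\ge1/2}$ are tight in $C([1/2,\infty),\calP)$, and every limit law is carried by weak solutions.

By \eqref{eq:povzner}, these solutions satisfy $M_k(f_t)\le\Lambda_k$ for $t\ge1$, with $\Lambda_k$ depending only on $k$ and $\gamma$. Let $\calK$ be the set of weak solutions on $[0,\infty)$ which satisfy these bounds at all times. It is invariant under time shifts, and compact by Ascoli's theorem. Under any limit law, $(f_{1+t})_{t\ge0}\in\calK$ almost surely. Choose $\Lambda$ larger than the supremum of $\int[v]^{2+\gamma}\dd f_0$ over $\calK$.

Let $g:\calP\to[0,1]$ be continuous, with $g(\calM)=0$ and $g=1$ outside $U$. By Theorem~\ref{th:known} and the moment bounds, $g(f_t)\to0$ for each $f\in\calK$. We claim that
\[
\sup_{f\in\calK}\frac1\tau\int_0^\tau g(f_t)\,\dd t\longrightarrow0\qquad(\tau\to\infty).
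\]
If not, a subsequence of occupation measures of the shift would converge to a shift invariant probability $Q$ on $\calK$ with $\int g(f_0)\,\dd Q>0$. But $\int g(f_0)\,\dd Q=\int g(f_t)\,\dd Q\to0$ by dominated convergence, a contradiction.

For large $\tau$, consider the set of paths with $\sup_{[1,\tau]}\int[v]^{2+\gamma}\dd f_t<\Lambda$ and $\int_1^\tau g(f_t)\dd t<\epsilon\tau$. It is open, and has probability one under every limit law. The portmanteau theorem gives $\mathbb P_{x^N}(\mathcal A)\to1$. This proves the lemma, since the sequence $x^N$ was arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{th:hard}}

{\bf Step 1: The functional and the coupling.} Let $\kappa=C_1C_2/\lambda_*$, and apply Lemma~\ref{lem:modes} with $\eta=c_0/(4C_1+4\kappa)$. This fixes $U$ and $\psi_1,\dots,\psi_n$, independently of $N$. Define
\[
\boxed{F=F_1+\kappa\sum_{k=1}^nh(\psi_k)^2,\qquad\Omega=\one_{\mu_v\in U}\,\Omega_* .}
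\]
The $\psi_k$ have bounded gradients, so $I\le F\le CI$ at every configuration. By \eqref{eq:h} and Lemma~\ref{lem:qv},
\[
\calG F\le\calG F_1+2\kappa\sum_kh(\psi_k)h(L_{\mu_v}\psi_k)+CN^{-1/2}(D+mI),\qquad\calQ(F)\le CF(D+mI).
\]

{\bf Step 2: A differential inequality.} Suppose first that $\mu_v\in U$. Then $m\le C$, and Lemmas~\ref{lem:creation}(ii) and~\ref{lem:modes} give, for large $N$,
\[
\calG F\le-c_0D+(C_1+\kappa)\eta I+(C_1C_2-\kappa\lambda_*)\sum_kh(\psi_k)^2+CN^{-1/2}D\le-\frac{c_0}2D .
\]

Suppose next that $\mu_v\notin U$. Since $\psi_k$ has compact support, $|\nabla L_{\mu_v}\psi_k(u)|\le C(m+[u]^{1+\gamma})$. By the Cauchy--Schwarz inequality,
\[
|h(\psi_k)h(L_{\mu_v}\psi_k)|\le C\big(mI+(mI)^{1/2}D^{1/2}\big).
\]
Lemma~\ref{lem:creation}(i) and Young's inequality then give $\calG F\le-\frac12D+CmI$ for large $N$.

Assume $q_0\ne0$. Then $q_t$ never vanishes, because \eqref{eq:q} is linear with bounded coefficients. For $p>1$,
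\[
\calG(F^p)=pF^{p-1}\Big(\calG F+\frac{p-1}2\,\frac{\calQ(F)}F\Big).
\]
Fix $p$ so close to $1$ that the last term uses at most half of the negative multiple of $D$ found above. On $U$ this relies on $mI\le CD$. Since $F\le CD$, we obtain constants $c,C_3>0$ such that, for all large $N$,
\[
\calG(F^p)\le pF^p\big(-c+C_3\,m\,\one_{\mu_v\notin U}\big).
\]

{\bf Step 3: Contraction at a fixed time.} Set
\[
\Xi_t=-ct+C_3\int_0^tm_s\one_{\mu_s\notin U}\,\dd s .
\]
The process $F(V_t,q_t)^p\e^{-p\Xi_t}$ is a nonnegative local supermartingale, hence a supermartingale. With $1/p+1/p'=1$, H\"older's inequality and $I\le F\le CI$ give
\begin{equation}\label{eq:holder}
\E_x\av{|q_t|^2}\le C\big(\E_x\e^{p'\Xi_t}\big)^{1/p'}\av{|q_0|^2}.
\end{equation}

Apply Lemma~\ref{lem:time} with $\epsilon=c/(2C_3\Lambda)$. On the event $\mathcal A$,
\[
\Xi_\tau\le-\frac{c\tau}2+C_3\int_0^1m_s\,\dd s .
\]
For fixed large $\tau$, the contribution of the complement of $\mathcal A$ to $\E_x\e^{p'\Xi_\tau}$ tends to $0$ as $N\to\infty$, uniformly in $x$. This follows from the Cauchy--Schwarz inequality and Lemmas~\ref{lem:exp} and~\ref{lem:time}. Using Lemma~\ref{lem:exp} once more, on $[0,1]$, we get
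\[
\limsup_{N\to\infty}\sup_{x\in\Sp}\big(\E_x\e^{p'\Xi_\tau}\big)^{1/p'}\le C\e^{-c\tau/2},
\]
with $C$ independent of $\tau$.

We can therefore fix $\tau$, and then $N_0$, so that the right side of \eqref{eq:holder} at time $\tau$ is at most $\frac14\av{|q_0|^2}$ for all $N\ge N_0$ and all $(x,q_0)$. After increasing $N_0$, Lemma~\ref{lem:exp} shows that it is at most $C_4^2\av{|q_0|^2}$ for all $t\le\tau$, with $C_4$ independent of $N$.

{\bf Step 4: Iteration.} By Lemma~\ref{lem:inf}, $P_\tau$ is $\frac12$-Lipschitz for $W_2$, and $P_t$ is $C_4$-Lipschitz for $t\le\tau$. The semigroup property gives the theorem, with $\lambda=(\log2)/\tau$ and $C=2C_4$. \qed

\end{document}
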